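\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmn}{Theorem}
\newtheorem*{corn}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FP}{\mathfrak{P}}
\newcommand{\FR}{\mathfrak{R}}
\newcommand{\FZ}{\mathfrak{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
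\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\CExt}{\mathcal{E}xt}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Quot}{\operatorname{Quot}}
\newcommand{\Chow}{\operatorname{Chow}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\vdim}{\operatorname{vdim}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Ob}{\mathrm{Ob}}

\begin{document}

\title[Balanced stable pairs and Gopakumar--Vafa invariants]{Balanced stable pairs and Gopakumar--Vafa invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compactify the Hilbert scheme of Cohen--Macaulay curves in a smooth projective threefold by a projective scheme with a perfect obstruction theory, the moduli space of balanced pairs. For every threefold and every curve class, we prove that its virtual classes are exactly the coefficients of the stable pair series in the Gopakumar--Vafa basis $q^{1-g}(1+q)^{2g-2+\beta\cdot \mathrm{c}_1(X)}$. If $-K_X$ is nef, it follows that the series of unramified Gromov--Witten invariants and of balanced invariants are the expansions of one rational function of the genus variable, at zero and at infinity. This expresses the Gopakumar--Vafa invariants of all Calabi--Yau classes, primitive or not, in closed form through integer virtual counts of curves.
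\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Nesterov \cite{N} proved that the unramified Gromov--Witten invariants of Kim, Kresch, and Oh \cite{KKO} are the Gopakumar--Vafa invariants of a threefold when the curve class is Fano, or Calabi--Yau and primitive. In the remaining Calabi--Yau classes multiple covers contribute, and the unramified invariants are in general fractions which do not vanish in large genus.

Here we introduce a moduli space that treats all classes alike. It compactifies the Hilbert scheme of Cohen--Macaulay curves, and we call its points \textit{balanced pairs} (Definition \ref{balanced}). The space $R_n(X,\beta)$ of balanced pairs of class $\beta$ and Euler characteristic $n=1-g$ is a projective scheme with a perfect obstruction theory, and it is empty for large $g$. Our main result determines its virtual classes in closed form, in terms of the moduli spaces $P_n(X,\beta)$ of stable pairs \cite{PT1}. Let $\cyc$ denote the maps from these spaces to the Chow variety.

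\begin{thmn}[Theorem \ref{main}]
Let $X$ be any smooth projective threefold and $\beta$ any non-zero curve class. In the homology of $\Chow(X,\beta)$, we have
\[
\sum_n \cyc_*[P_n(X,\beta)]^{\vir}\,q^n=\sum_g \cyc_*[R_{1-g}(X,\beta)]^{\vir}\;q^{1-g}(1+q)^{2g-2+\beta\cdot \mathrm{c}_1(X)}.
\]
\end{thmn}

The factor on the right is the contribution of a smooth curve of genus $g$, found in \cite{PT1}. The Theorem says that the same factor governs singular curves and non-reduced curves of every multiplicity, without correction terms.

Combined with the theorems of Nesterov and Pardon \cite{Pa}, it gives a correspondence between maps and curves in which both sides are graded by the genus, and no change of variables is needed.

\begin{corn}[Corollaries \ref{twosides} and \ref{GV}]
Assume that $-K_X$ is nef.
\begin{itemize}
\item[(1)] For every class $\beta\neq 0$ and all $\gamma_i\in H^*(X)$, the series of disconnected unramified invariants and of balanced invariants,
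\[
\sum_g\langle\gamma_1\cdots\gamma_m\rangle^{uGW}_{g,\beta}\,w^{g-1}
\quad\text{and}\quad
\sum_g\langle\gamma_1\cdots\gamma_m\rangle^{bal}_{g,\beta}\,w^{g-1},
\]
are the expansions of the same rational function at $w=0$ and at $w=\infty$.
\item[(2)] Let $X$ be Calabi--Yau, with Gopakumar--Vafa invariants $n_{g,\beta}$ and connected balanced invariants $r_{g,\beta}$. Let $w_k$ be the polynomial which expresses $4\sin^2(ku/2)$ in terms of $w=4\sin^2(u/2)$. For every class $\beta\neq 0$,
\[
\sum_g r_{g,\beta}\,w^{g-1}=\sum_{k\beta'=\beta}\frac1k\sum_{g\geq 0} n_{g,\beta'}\,w_k^{\,g-1}\quad\text{in }\BQ(\!(w^{-1})\!).
\]
In particular, $r_{0,\beta}=n_{0,\beta}$ for all $\beta$, and $r_{g,\beta}=n_{g,\beta}$ for primitive $\beta$.
\end{itemize}
\end{corn}

\subsection{Multiple covers}
Consider a $(-1,-1)$-curve $L$ in a Calabi--Yau threefold, and assume that $2L$ is the only effective cycle in its class. The rational function attached to $2[L]$ is
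\[
\frac{2}{w^2(4-w)}=
\begin{cases}
\frac12w^{-2}+\frac18w^{-1}+\frac1{32}+\dots & \text{at } w=0,\\[2pt]
-2w^{-3}-8w^{-4}-32w^{-5}-\dots & \text{at } w=\infty.
\end{cases}
\]
The first line counts double covers of $L$. The second counts double structures on $L$. Those of Euler characteristic $n$ are given by maps $\CO(2-n)\to\CO(-1)^{\oplus2}$ up to scale, and the coefficient $(-2)^{2n-5}$ is the Euler number of the bundle $H^1(L,\CO(4-2n))\otimes\CO(-2)$ on the resulting $\p^{2n-5}$. Thus, on passing from $w=0$ to $w=\infty$, multiple covers are exchanged for multiple structures.

The idea of such an exchange is not new. H{\o}nsen \cite{Ho} compactified the space of embedded curves by finite, generically embedding maps from Cohen--Macaulay curves. Every balanced pair determines such a map (Proposition \ref{algebra}). Nekrasov and Okounkov \cite{NO} proposed maps from Cohen--Macaulay curves as a model for membranes, and worked out the case of twice a smooth curve. Giacchetto, Pandharipande, and Schuler \cite{GPS} stress that a modular description of membranes in non-primitive classes is still missing.

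For Calabi--Yau threefolds and irreducible classes, the expansion of the stable pair series in the basis $q^{1-g}(1+q)^{2g-2}$ was studied by Pandharipande and Thomas \cite{PT2} by means of the Behrend function. There the coefficients are defined by the expansion. The Theorem realises each of them as the degree of a virtual class.

\subsection{Integrality and finiteness}
Balanced invariants with integral insertions are integers, because $R_n(X,\beta)$ is a scheme. They vanish for large $g$, because it is then empty. If all cycles of class $\beta$ are reduced, only finitely many of the spaces $R_n(X,\beta)$ are non-empty. The stable pair series is then a finite sum of Gopakumar--Vafa terms, on an arbitrary threefold (Corollary \ref{reduced}). The rationality theorems of \cite{Pa,AJ} require positivity assumptions on $-K_X$ or on $\beta$.

Two limitations should be noted. First, the comparison with maps relies on \cite{Pa}, and part (2) of the Corollary also uses \cite{DIW}. We therefore do not obtain a new proof of the integrality and finiteness theorems of \cite{IP,DIW}. Second, if $\beta$ is not primitive and $g>0$, then $n_{g,\beta}$ is in general not itself a balanced invariant. It is recovered from the Corollary by M\"obius inversion.

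\subsection{Li--Zinger formula}
The Theorem is an analogue for sheaves of the formula of Li and Zinger \cite{LZ}, which compares standard and reduced Gromov--Witten invariants in genus one. The points of the cokernel of a stable pair play the role of contracted components. From reduced Gromov--Witten theory \cite{VZ,HL,CMMP} we borrow the idea of isolating a main component by flattening a sheaf over a smooth base. Our spaces lie over the incidence correspondence between the Hilbert scheme and the space of stable pairs, the two sides of the wall studied in \cite{ST}.

The proof has two parts. We first decompose the virtual class of stable pairs according to the length of the cokernel. This decomposition is not canonical, and we never describe its terms. We then show that each term is a multiple of a balanced class, in the spirit of virtual pushforwards \cite{Ma}. The multiple is unchanged under very general deformations of a complex, and this lets us compute it on smooth curves.

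\subsection{Organisation of the paper}
Balanced pairs are defined in Section \ref{secmoduli}. Section \ref{secframes} introduces framings and describes the curves underlying balanced pairs. The decomposition is constructed in Section \ref{secdec}, and its coefficients are computed in Section \ref{sechecke}. The applications are in Section \ref{secGV}.

\subsection{Conventions}
We work over $\BC$. We fix a smooth connected projective threefold $X$ with a very ample line bundle $\CO(1)$, a class $\beta\neq0$, and set $d_\beta=\beta\cdot\mathrm{c}_1(X)$. Amplitude means Tor amplitude, and $\CH^i$ denotes a cohomology sheaf.

Stacks are higher derived Artin stacks, locally of finite type. Fibre products are derived, and $S^{\mathrm{cl}}$ is the classical truncation of $S$. A morphism is \textit{quasi-smooth} if its relative tangent complex $\BT$ is perfect with amplitude in degrees $\leq1$.

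We write $H_*$ for Borel--Moore homology with rational coefficients. Since our identities can be checked after an extension of scalars, \'etale homology serves equally well. We use the following properties, see \cite{Kh}.
\begin{itemize}
\item A quasi-smooth morphism $f$ has a pullback $f^!$. It is functorial, compatible with cap products, and commutes with proper pushforward in fibre squares. For a quasi-smooth derived scheme $S$, the class $[S]^{\vir}$ is the pullback of the class of a point, and it agrees with that of \cite{BF}.
\item Pullback to an affine bundle or a vector bundle stack is bijective. There is a localisation sequence, and $H_i$ vanishes above twice the dimension.
\item There are bivariant groups $H_*(Y/T)$, which can be pulled back along any $T'\to T$ compatibly with the operations above. We have $H_*(T/T)=H^{-*}(T)$, and $H_*(Y/T)=H_*(Y)$ if $T$ is smooth of dimension zero. The bivariant product is graded commutative.
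\end{itemize}

If $T$ is a derived scheme with a finite morphism to $\p^N$, a \textit{Jouanolou cover} of $T$ is the pullback of the complement of the incidence divisor in $\p^N\times(\p^N)^\vee$. It is affine, and it is an affine bundle over $T$.

\section{Moduli spaces of balanced pairs}\label{secmoduli}

\subsection{Stable pairs}\label{secpairs}
A stable pair is a section $\CO_X\to F$ of a pure one-dimensional sheaf with cokernel of finite length. We regard it as a complex $I$ in degrees $0$ and $1$. It has amplitude $[-1,1]$, and $\CH^0(I)=I_C$ is the ideal of a Cohen--Macaulay curve.

Conversely, let $I$ be a complex of amplitude $[-1,1]$ whose only cohomology sheaves are such an ideal $\CH^0(I)=I_C$ and a finite length sheaf $\CH^1(I)$. Then $I$ is a stable pair. Indeed, the inclusion of $I_C$ extends uniquely to $I\to\CO_X$, the cone $F$ is a sheaf, and $\Hom(\CO_x,F)=\Ext^1(\CO_x,I)=0$ for all $x\in X$.

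The space $P_n=P_n(X,\beta)$ is open in the derived stack of perfect complexes with trivialised determinant \cite{PT1,STV}. It is quasi-smooth of virtual dimension $d_\beta$, with tangent complex $\RHom(I,I)_0[1]$. Its truncation is projective, and is polarised by a product of determinants of cohomology, which extends to $P_n$.

Let $n_0$ be the minimum of $\chi(\CO_C)$ over the curves of class $\beta$. The cokernel of a pair in $P_n$ has length at most $n-n_0$. In particular, $P_n$ is empty for $n<n_0$.

\begin{defn}
An \textit{admissible family} is a quasi-smooth derived scheme $S$ of finite type with a perfect complex $I$ on $X\times S$, of rank $1$ and amplitude $[-1,1]$. We require that, for every closed point $s$, the sheaf $\CH^1(I_s)$ has finite length, and the composition
\begin{equation}\label{localob}
H^1(\BT_{S,s})\to\Ext^2(I_s,I_s)\to H^0(\CExt^2(I_s,I_s))
\end{equation}
is surjective.
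\end{defn}

Since $I_s$ and $I_s^\vee$ lie in degrees $\leq1$, we have
\begin{equation}\label{ext2}
\CExt^2(I_s,I_s)=\CH^1(I_s^\vee)\otimes\CH^1(I_s).
\end{equation}

\begin{lemma}\label{Padm}
The universal family over $P_n$ is admissible.
\end{lemma}
\begin{proof}
By (\ref{ext2}), the triangle $I_C\to I\to\CH^1(I)[-1]$ gives an exact sequence
\[
\Ext^2(I,I)\to H^0(\CExt^2(I,I))\to\Ext^3(I,I_C)\to\Ext^3(I,I).
\]
The last arrow is Serre dual to
\[
\Hom(I,I\otimes K_X)\to\Hom(I_C,I\otimes K_X)=H^0(K_X),
\]
which is surjective because of the multiples of the identity. Hence the first arrow is surjective. It kills the summand $H^2(\CO_X)$, so it remains surjective on the traceless part.
\end{proof}

\subsection{Punctual complexes}
Let $\FP$ be the classical stack of complexes $Q$ on $X$ with finite support and with cohomology in degrees $0$ and $1$. It is open in the truncation of the stack of perfect complexes of \cite{TV}.

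The zero complex is an open point of $\FP$. Let $\FZ\subset\FP$ be its closure, with the reduced structure. Resolution of singularities can be chosen to commute with smooth morphisms \cite[Theorem 3.36]{Ko}. It therefore descends from an atlas to a resolution
\[
\FR\to\FZ,
\]
which is projective over every quasi-compact open substack. The stack $\FR$ is smooth and contains the zero complex as a dense open point, so it has dimension zero.

\begin{lemma}\label{lengths}
If $Q\in\FZ(\BC)$, then $\CH^0(Q)$ and $\CH^1(Q)$ have the same length at every point of $X$.
\end{lemma}
\begin{proof}
The complex $Q$ is the closed fibre of a family over a complete discrete valuation ring whose generic fibre is zero. This family is a direct sum indexed by the points of the support of $Q$, and each summand has constant Euler characteristic.
\end{proof}

\subsection{Definition of balanced pairs}
A morphism of complexes $u\colon I\to Q$ is \textit{full} if its fibre $J=\cone(u)[-1]$ has no cohomology in positive degrees. If $I$ lies in degrees $\leq 1$ and $Q\in\FP$, this means that $u$ is bijective on $\CH^1$ and surjective on $\CH^0$.

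Let $I$ be a perfect complex on $X\times S$, and let $\mathfrak{T}$ be a classical stack over $\FP$. We denote by
\[
N(S,\mathfrak{T})\to S\times\mathfrak{T}
\]
the derived stack of full morphisms $I\to Q$. It is open in the total space of the perfect complex $\RHom(I,Q)$.

\begin{lemma}\label{qs}
If $S$ is admissible, then $N(S,\mathfrak{T})\to\mathfrak{T}$ is quasi-smooth of relative virtual dimension $\vdim(S)+\chi(Q)$.
\end{lemma}
\begin{proof}
At a closed point, there is a triangle
\[
\RHom(I,Q)\to\BT_{N(S,\mathfrak{T})/\mathfrak{T}}\to\BT_S.
\]
The first term has Euler characteristic $\chi(Q)$ and lies in degrees $\leq2$. By (\ref{ext2}) and fullness, $\Ext^2(I,Q)=H^0(\CExt^2(I,I))$. The connecting map $H^1(\BT_S)\to\Ext^2(I,Q)$ is (\ref{localob}), so it is surjective.
\end{proof}

\begin{defn}\label{balanced}
The moduli space of \textit{balanced pairs} is
\[
R_n=R_n(X,\beta):=N(P_n,\FR).
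\]
\end{defn}

\begin{thm}\label{moduli}
The space $R_n$ is a quasi-smooth derived scheme of virtual dimension $d_\beta$, with projective truncation. The morphism $R_n\to P_n$ is an isomorphism over the open locus of surjective pairs, that is, over the Hilbert scheme of Cohen--Macaulay curves.
\end{thm}
\begin{proof}
Quasi-smoothness and the dimension follow from Lemmas \ref{Padm} and \ref{qs}.

Consider a family of full morphisms $I\to Q$ over a classical scheme, where $I=[\CO\to F]$ is a stable pair. On each fibre, $J$ is the kernel of $I_C\to\CH^0(Q)$. Hence $J$ is a flat family of sheaves, and $J\to I\to\CO$ is injective on fibres. So $J$ is the ideal of a flat family of subschemes $Z$, and
\[
Q=[\CO_Z\to F].
\]
Conversely, if the section of $F$ factors through $\CO_Z$, then $I_Z\to\CO$ lifts uniquely to $I$. It follows that $N(P_n,\FZ)^{\mathrm{cl}}$ is a closed subscheme of the product of $P_n^{\mathrm{cl}}$ with the Hilbert scheme of subschemes of class $\beta$ and Euler characteristic $n$. The scheme $R_n^{\mathrm{cl}}$ is projective over it.

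If $\CH^1(I)=0$, then $Q=0$ by Lemma \ref{lengths}. This proves the last claim.
\end{proof}

Concretely, a balanced pair is a morphism $\CO_Z\to F$ whose kernel and cokernel can cancel each other in a deformation of the complex $[\CO_Z\to F]$, together with a point of the resolution.

\section{Framed complexes}\label{secframes}

\subsection{Extensions of punctual complexes}
Let $\FM_k$ be the classical stack of sheaves of length $k$ on $X$. Let $\FF_k$ be the classical stack which parametrises a point of $\FR$ with underlying complex $Q_0$, a sheaf $B\in\FM_k$, and a morphism $\kappa\colon B[-2]\to Q_0$. We map $\FF_k$ to $\FP$ by $Q=\cone(\kappa)$, so that there is a triangle
\[
Q_0\to Q\to B[-1].
\]
We have $\FF_0=\FR$ and $\chi(Q)=-k$. By Lemma \ref{lengths}, $Q$ and $\CH^1(Q)$ have the same support.

A superscript $\ell$ will denote the open substack on which $\CH^1(Q)$ has length at most $\ell$. The stack $\FF_k^\ell$ is of finite type, and it is the preimage of $\FR^{\ell-k}$.

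\subsection{Framings}
Fix $\ell$. For integers $a,b,r,s$ with $s\geq r+3$, set
\[
E_0=\CO(-a-b)^{\oplus s},\qquad E_1=\CO(-a)^{\oplus r}.
\]
Let $A\subset\Hom(E_0,E_1)$ be the open set of matrices $m$ whose cokernel has length at most $\ell$. Let $\sigma=[E_0\to E_1]$ be the universal complex on $X\times A$, in degrees $0$ and $1$. For $k\leq\ell$, we define
\[
\pi_k\colon A_k:=N(A,\FF_k)\to\FF_k^\ell .
\]

\begin{lemma}\label{frames}
Assume that $b$ is large in terms of $\ell$.
\begin{itemize}
\item[(1)] The morphism $\pi_k$ is smooth, and $A_k$ is a classical scheme, proper over $A$.
\item[(2)] The scheme $A_0$ is smooth and connected, and $A_0\to A$ is birational.
\item[(3)] If $r$ and $s-r$ are large in terms of $\ell$, then $\pi_k^!\colon H_i(\FF^\ell_k)\to H_{i+2\dim\pi_k}(A_k)$ is bijective for all $i\geq0$.
\end{itemize}
\end{lemma}
\begin{proof}
We build $A_k$ from $\FF_k^\ell$ in two stages. The morphisms $E_1[-1]\to Q$ form a vector bundle stack. Restrict to those which are surjective on $\CH^1$. Their cones form a flat family of sheaves $G$, with $Q=[G\to E_1]$. On fibres, we have
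\[
0\to\CH^0(Q)\to G\to E_1\to\CH^1(Q)\to0,
\]
where both outer terms have length at most $\ell$. Hence $G(a+b)$ is globally generated without higher cohomology for $b$ large in terms of $\ell$, and the groups $\Hom(E_0,G)$ form a vector bundle.

A matrix $m$ together with an extension of $E_1[-1]\to Q$ to $\sigma$ is the same as a morphism $E_0\to G$. The extension is full if and only if $E_0\to G$ is surjective. So $A_k$ is open in the vector bundle, and $\pi_k$ is smooth. In particular, $A_k$ is classical.

The quotients $G$ through which $m$ factors form a closed subscheme of $A\times\Quot(E_0)$. The remaining data are a quotient $B$ of $\CH^1(Q)$ and a lift of $Q_0$ to $\FR$, and they are parametrised by a proper scheme. This proves (1).

The scheme $A_0$ is smooth over $\FR$, so the locus where $Q=0$ is dense in it. This locus is the set of surjective matrices, which is dense in $A$ because $s\geq r+3$. This proves (2).

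The loci removed in the two stages have codimension at least $r-\ell+1$ and $s-r-4\ell-2$ in every fibre. For the second bound, note that $G$ needs at most $r+4\ell$ generators at each point. The dimension of $\FF_k^\ell$ does not depend on $r$ and $s$. So (3) follows from homotopy invariance and the localisation sequence.
\end{proof}

We write $K$ for the kernel of $E_0\to G$ on $X\times A_0$. It is flat over $A_0$, and it is the fibre of $\sigma\to Q$.

\begin{lemma}\label{presentation}
Let $I$ be a complex on $X$ of amplitude $[-1,1]$, with a full morphism $u\colon I\to Q$ to a point of $\FR^\ell$. For suitable $a,b,r,s$, with $b$ as large as we wish, there are a point of $A_0$ over this point, a vector bundle $V$ on $X$, and a morphism $d\colon V\to K$, such that
\[
I=\cone(V\xrightarrow{\ d\ }K\to\sigma)
\]
and $u$ is induced by $\sigma\to Q$.
\end{lemma}
\begin{proof}
For large $a$, choose $E_1[-1]\to I$ surjective on $\CH^1$. Its cone has amplitude $[-1,0]$. For large $b$, choose a morphism from $E_0$ to this cone which is surjective on $\CH^0$. We obtain $\sigma\to I$, whose cone is $V[1]$ for a vector bundle $V$. The composition $\sigma\to I\to Q$ is full, and $u$ provides the lift of $V\to\sigma$ to $K$.
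\end{proof}

\subsection{Cohen--Macaulay curves}

\begin{prop}\label{algebra}
If $\CO_X\to F$ lies in the image of $R_n\to P_n$, then $F$ is a commutative $\CO_X$-algebra whose unit is the given section. Thus $\Spec F\to X$ is a finite morphism from a Cohen--Macaulay curve of arithmetic genus $1-n$, which is an embedding away from finitely many points.
\end{prop}
\begin{proof}
By purity, the algebra structure is unique if it exists. So it is enough to construct it at a point $x$ in the support of the cokernel.

Apply Lemma \ref{presentation}, and choose a smooth pointed curve $(T,0)\to A_0$ through the resulting point, on which $m$ is generically surjective. Let $\Lambda$ be the local ring of $X\times T$ at $(x,0)$, and $U$ its punctured spectrum. Since $V$ is free near $x$, the morphism $d$ extends over $\Lambda$. We obtain a complex $\CI$ of amplitude $[-1,1]$ over $\Lambda$, which restricts to $I$, and whose $\CH^1$ is supported at the closed point.

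On $U$, the complex $\CI$ has rank $1$ and amplitude $[-1,0]$. Maximal minors therefore define a morphism $\CI\to\det\CI\cong\Lambda$ on $U$. It extends over the closed point, because the local cohomology of $\CI^\vee$ there vanishes in degrees $<3$. By the Hilbert--Burch theorem, it restricts to $I\to\CO_X$ up to a unit.

The cone $\CF$ of this morphism restricts to $F$. So it is a Cohen--Macaulay $\Lambda$-module of dimension two, and $\CF=H^0(U,\CF)$. On $U$, it is a quotient of the structure sheaf. Hence $\CF$ is a $\Lambda$-algebra, and so is its restriction $F$.
\end{proof}

\section{Decomposition of virtual classes}\label{secdec}

\subsection{Statement}
A \textit{descendant} $D$ is a monomial in symbols $\ch_j(\gamma)$, where $\gamma\in H^i(X)$ and the degree $2j+i-6$ of each symbol is non-negative. For a perfect complex $I$ on $X\times S$, we obtain a class $D(I)\in H^*(S)$ by substituting $\int_X\gamma\cdot\ch_j(I)$.

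A collection of admissible families $(S,I)$ with affine bases is \textit{bounded by} $\ell$ if:
\begin{itemize}
\item the dimension of $S^{\mathrm{cl}}$, the length of every $\CH^1(I_s)$, and the dimension of $H^0$ of the derived fibre of $I$ at every closed point of $X\times S$ are at most $\ell$;
\item for all but finitely many of the families, $\CH^1(I)$ is flat over $S^{\mathrm{cl}}$.
\end{itemize}

For an admissible family, consider the projections
\[
S\xleftarrow{\ p\ }N(S,\FF_k)\xrightarrow{\ \phi\ }\FF_k .
\]
The morphism $\phi$ is quasi-smooth by Lemma \ref{qs}. We will see in Step 2 below that $p$ is proper.

\begin{prop}\label{decomposition}
Given a collection bounded by $\ell$, there are finitely many integers $k_\alpha\leq\ell$, descendants $D_\alpha$, and classes
\[
\xi_\alpha\in H_{2k_\alpha+\deg D_\alpha}(\FF^\ell_{k_\alpha}),
\]
such that every family in the collection satisfies
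\begin{equation}\label{dec}
[S]^{\vir}=\sum_\alpha D_\alpha(I)\cap p_*\phi^!\xi_\alpha .
\end{equation}
Moreover, for the framing used in the proof, each $\pi_{k_\alpha}^!\xi_\alpha$ is of the form $z_*(\zeta\cap[Z])$. Here $Z$ is a smooth quasi-projective variety, $z\colon Z\to A_{k_\alpha}$ is proper, and $\zeta\in H^*(Z)$.
\end{prop}

The essential point is that the same $D_\alpha$ and $\xi_\alpha$ serve for the whole collection.

\subsection{Proof of Proposition \ref{decomposition}}
We take $a=0$. We then choose $r$, $b$, and $s$ large, in this order, so that all parts of Lemma \ref{frames} apply. We will use Forster's theorem \cite{Fo}: over a Noetherian ring of dimension at most $\ell$, a finite module which is locally generated by $\nu$ elements is generated by $\nu+\ell$ elements.
\smallskip

\textit{Step 1: the local model.}
Let $\Delta\subset X\times A$ be the support of the cokernel of the universal matrix, with ideal $\CJ$. It is finite over $A$. On $X\times A_0$, the morphism $G\to E_1$ is an isomorphism away from $\Delta$, by Lemma \ref{lengths}. Its inverse therefore extends to a morphism $\CJ^NE_1\to G$ for some $N$.

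For large $e$, three general sections of $\CJ^N(e)$ cut out a subscheme $W_1\subset X\times A$ which is finite over $A$. Indeed, vanishing on a given positive-dimensional subvariety of a fibre imposes more than $\dim A$ conditions. As $W_1$ is a relative complete intersection, all powers of its ideal define flat subschemes.

The morphism $I_{W_1}E_1\to G$ is injective on the fibres over $A_0$, because its composition with $G\to E_1$ is. Hence
\[
Q\simeq[G_0\to G_1],\qquad G_0=G/I_{W_1}E_1,\quad G_1=E_1|_{W_1},
\]
where $G_0$ and $G_1$ are finite and flat over $A_0$. Let $W$ be the subscheme defined by a power of $I_{W_1}$ which annihilates both.

Put $\rho=s-r-1$. Let $\CB\to A_0$ be the scheme of morphisms from the fibres of $W$ to the Grassmannian of $\rho$-planes in $\BC^{\rho+\ell}$. It is smooth, and there is a universal bundle $V$ on $W_\CB$. We define $Y\to\CB$ to be the total space of
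\[
\RHom(V,Q)=[\Hom(V,G_0)\to\Hom(V,G_1)].
\]
This is a two-term complex of vector bundles, so $Y$ is a quasi-smooth derived scheme. It does not depend on the family $S$.
\smallskip

\textit{Step 2: framing a family.}
Let $(S,I)$ be in the collection. The sheaf $\CH^1(I)$ is finite over the affine scheme $S^{\mathrm{cl}}$. By Forster's theorem, there is a surjection $E_1\to\CH^1(I)$ once $r\geq2\ell$.

Its kernel is the image of a morphism $m_1\colon\CO(-b)^{\oplus s_1}\to E_1$, where $b$ and $s_1$ can be chosen uniformly. For finitely many families this is clear. For those with flat $\CH^1(I)$, the twist of the kernel by $\CO(b)$ is generated by its direct image, which is a vector bundle of bounded rank, and Forster's theorem applies again. Extending $m_1$ by zero to $E_0$ and lifting it to $S$, we obtain a morphism $S\to A$.

Let $\widehat W$ be the formal completion of $X\times S$ along $W_S$. It is affine, so vector bundles on it are projective. The presentation of $\CH^1(I)$ therefore lifts to a morphism
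\[
[\CO(-b)^{\oplus s_1}\to E_1]\to I\quad\text{on }\widehat W,
\]
which is bijective on $\CH^1$. The sheaf $\CH^0$ of its cone is a quotient of $\CH^0(I)$, and it is locally generated by $\ell+r$ elements. If $s\geq s_1+2\ell+r$, we can map the remaining summands of $E_0$ to $I$ so that they generate it. We obtain a triangle
\begin{equation}\label{triangle}
V\to\sigma\to I\quad\text{on }\widehat W,
\end{equation}
in which $V$ is a vector bundle of rank $\rho$.

On $N(S,\FF_k)$, the complex $Q$ is supported on $\Delta_S\subset W_S$. Morphisms to $Q$ can thus be computed on $\widehat W$. A morphism $I\to Q$ is full if and only if its composition with $\sigma\to I$ is. By (\ref{triangle}),
\begin{equation}\label{zerolocus}
N(S,\FF_k)=\{\text{derived zero locus of }V\to\sigma\to Q\}\subset S\times_AA_k .
\end{equation}
This is a closed immersion, since $\RHom(V,Q)$ has amplitude $[0,1]$. In particular, $p$ is proper, and $\phi$ lifts to a quasi-smooth morphism $\widetilde\phi\colon N(S,\FF_k)\to A_k$.

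Finally, let $\widetilde S=S\times_AA_0$. By Lemma \ref{frames} (2), the class $[\widetilde S]^{\vir}$ pushes forward to $[S]^{\vir}$. By Forster's theorem, $V|_{W_S}$ is a subbundle of the trivial bundle of rank $\rho+\ell$. Together with the composition $V\to\sigma\to Q$, this defines a morphism
\[
\psi\colon\widetilde S\to Y\quad\text{over }A_0.
\]

\textit{Step 3: the morphism $\psi$ is quasi-smooth.}
We have to show that
\[
H^1(\BT_{\widetilde S/A_0})=H^1(\BT_{S/A})\to H^1(\BT_{Y/A_0})
\]
is surjective at every closed point. Write $I=[V\xrightarrow{d}E_0\xrightarrow{m}E_1]$ near $W$. The target is a quotient of $\Hom(V,\coker m)$.

An element of the source is a point of $S$ over the trivial square-zero extension $\BC\oplus\BC[1]$, along which $m$ is constant. It changes the null-homotopy of $m\circ d$ by some $h\in\Hom(V,E_1)$, and $\psi$ sends it to the image of $h$.

The elements which come from a tangent vector $m'\in\Hom(E_0,E_1)$ of $A$ give $h=\pm m'\circ d$. Since $b$ is large, they span the image of $\Hom(E_0,\coker m)$ in $\Hom(V,\coker m)$. By (\ref{ext2}), the quotient by this image is $H^0(\CExt^2(I,I))$. The induced map from $H^1(\BT_S)$ to the quotient is (\ref{localob}), which is surjective. This proves the claim. We conclude that
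\begin{equation}\label{pullY}
[\widetilde S]^{\vir}=\psi^![Y]^{\vir}.
\end{equation}

\textit{Step 4: cycles on the local model.}
Let $\eta$ be a point of $A_0$, not necessarily closed. The fibre of $Y^{\mathrm{cl}}$ over $\eta$ is the vector bundle $\Hom(V,\CH^0(Q_\eta))$ over $\CB_\eta$. Take a finite extension of the residue field over which all points $x_1,\dots,x_j$ of $W_\eta$ are rational. Over this extension, $\CB_\eta$ is an iterated affine bundle over a product of $j$ Grassmannians. The Chow groups of the fibre are then generated by polynomials $\tau$ in the Chern classes of the bundles $x_i^*V$.

Let $Z$ be a smooth quasi-projective variety, proper over $A_0$, whose function field is this extension. Let $k$ be the common length of $\CH^0(Q_\eta)$ and $\CH^1(Q_\eta)$. After blowing up $Z$, we may assume that:
\begin{itemize}
\item the points $x_i$ extend to sections of $W_Z$;
\item $\CH^0(Q_\eta)$ extends to a subsheaf $T\subset G_0$ with flat quotient;
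\item $\CH^1(Q_\eta)$ extends to a flat quotient $B$ of $G_1$.
\end{itemize}
By flatness, the compositions $T\to G_1$ and $G_0\to B$ vanish. Put
\[
Q_Z=[G_0/T\to G_1].
\]
The fibre of $Q_Z\to B[-1]$ is generically zero, so it defines a morphism $Z\to\FZ$. After a further blow-up, this morphism lifts to $\FR$. The full morphism $\sigma\to Q_Z$ then defines a proper morphism $z\colon Z\to A_k$.

Let $Y_Z$ be the total space of the vector bundle $\Hom(V,T)$ over $\CB\times_{A_0}Z$. It is smooth, and the natural morphism $\iota_Z\colon Y_Z\to Y$ is proper. By Noetherian induction on $A_0$, the classes $\iota_{Z*}(\tau\cap[Y_Z])$ span the rational Chow groups of $Y^{\mathrm{cl}}$. We fix an expression
\begin{equation}\label{Ydec}
[Y]^{\vir}=\sum_{Z,\tau}\iota_{Z*}(\tau\cap[Y_Z])
\end{equation}
with finitely many terms, all of the same dimension.
\smallskip

\textit{Step 5: conclusion.}
By the triangle $T\to Q\to Q_Z$, lifting a morphism $V\to Q$ to $T$ is the same as trivialising its composition with $Q\to Q_Z$. Comparing with (\ref{zerolocus}), we find
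\[
\widetilde S\times_YY_Z=N(S,\FF_k)\times_{A_k}Z .
\]
By (\ref{pullY}) and (\ref{Ydec}), the class $[S]^{\vir}$ is the sum of the pushforwards of
\[
\tau\cap[N(S,\FF_k)\times_{A_k}Z]^{\vir}.
\]

By (\ref{triangle}), we have $\ch(x_i^*V)=x_i^*(\ch\sigma-\ch I)$. The K\"unneth decomposition of $\ch I$ therefore expresses $\tau$ as a finite sum of products $D(I)\cdot\zeta$. Here $D$ is a descendant, $\zeta\in H^*(Z)$ is homogeneous, and neither depends on $S$. Such a product contributes
\[
D(I)\cap p_*\widetilde\phi^{\,!}z_*(\zeta\cap[Z]).
\]
This class has degree $2\vdim(S)$, and $\phi$ has relative dimension $\vdim(S)-k$. So the class $z_*(\zeta\cap[Z])$ has degree $2k+\deg D+2\dim\pi_k$. By Lemma \ref{frames} (3), it equals $\pi_k^!\xi$ for a unique $\xi\in H_{2k+\deg D}(\FF_k^\ell)$. This completes the proof. \qed

\section{Hecke modifications}\label{sechecke}

\subsection{Hecke spaces}
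A \textit{Hecke base} is a derived scheme $T$ of finite type with a morphism to $\FR^{\ell-k}$, a perfect complex $I'$ on $X\times T$ of rank $1$ and amplitude $[-1,1]$, and a full morphism $u'\colon I'\to Q_0$. We impose no condition on the obstructions of $T$, and $I'$ need not be a stable pair.

Let $\mathsf{H}_k(T)$ be the derived stack over $T\times_\FR\FF_k$ of lifts $e\colon B[-2]\to I'$ of $\kappa$, such that $I=\cone(e)$ has amplitude $[-1,1]$.

\begin{lemma}\label{heckeproper}
The morphism $h\colon\mathsf{H}_k(T)\to T\times_\FR\FF_k$ is quasi-smooth of relative virtual dimension $-k$. The morphism $\mathsf{q}\colon\mathsf{H}_k(T)\to T$ is proper.
\end{lemma}
\begin{proof}
The relative tangent complex of $h$ is $\RHom(B[-2],J)$, where $J$ is the fibre of $u'$. Since $J$ lies in degrees $\leq0$ and has rank $1$, this complex lies in degrees $\leq1$ and has Euler characteristic $-k$.

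Put $B^D=\CExt^3(B,\CO)$. Over a classical base, $\kappa$ is determined by $e$, and $e$ is dual to a morphism of sheaves $\CH^1(I'^\vee)\to B^D$. The amplitude condition says that this morphism is surjective. Hence $\mathsf{H}_k(T)^{\mathrm{cl}}$ is the relative Quot scheme of length $k$ quotients of $\CH^1(I'^\vee)$.
\end{proof}

\begin{lemma}\label{heckeiso}
If $\ell\geq n-n_0$, then $R_{n-k}$ is a Hecke base, and
\[
N(P_n,\FF_k)\simeq\mathsf{H}_k(R_{n-k})\quad\text{over }\FF_k .
\]
\end{lemma}
\begin{proof}
Over a point of $\FF_k$, both sides parametrise morphisms from a triangle $B[-2]\to I'\to I$ to the triangle $B[-2]\to Q_0\to Q$ which are the identity on $B[-2]$. The morphisms $I'\to Q_0$ and $I\to Q$ have the same fibre, so one is full if and only if the other is.

The determinant of $B$ is canonically trivial on $X\times\FM_k$, since $B$ is flat with support of codimension three \cite{KM}. So trivialisations of $\det I$ and of $\det I'$ correspond. By Section \ref{secpairs}, $I$ is a stable pair if and only if $I'$ is one and $I$ has amplitude $[-1,1]$.
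\end{proof}

\subsection{Smooth curves}\label{sectest}
Let $C\subset X$ be a smooth, possibly disconnected curve with normal bundle $N_C$, and let $L$ be a line bundle on $X$. The sheaf $I_C\otimes L$, with $Q_0=0$, makes a point into a Hecke base. Its Hecke space $\mathsf{H}$ has truncation $\Sym^kC$. If $\mathcal{D}$ is the universal divisor, then the universal objects on $\Sym^kC$ are
\[
I=[\CO_X\to\CO_C(\mathcal{D})]\otimes L,\qquad B=\lambda\otimes L,\qquad\lambda:=\CO_{\mathcal{D}}(\mathcal{D}).
\]
By (\ref{ext2}), we have $\CExt^2(I,I)=\det N_C|_{\mathcal{D}}$. Its direct image is the tautological bundle $\Ob=(\det N_C)^{[k]}$, and
\begin{equation}\label{binomial}
\int_{\Sym^kC}\mathrm{c}_k(\Ob)=\binom{\deg N_C}{k},\qquad\deg N_C=C\cdot\mathrm{c}_1(X)-2\chi(\CO_C).
\end{equation}

We attach an admissible family to these data. The complex $I\otimes L^{-1}$ maps $\mathsf{H}$ to a derived moduli space $P$ of stable pairs. A high power of the polarisation of $P$ gives a finite morphism $\mathsf{H}\to\p^k$. Let $\mathsf{H}'$ be the associated Jouanolou cover, and let $U$ be its truncation. It is smooth and affine of dimension $2k$.

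By Lemma \ref{Padm}, the map $H^1(\BT_P|_U)\to\Ob$ is surjective. A splitting extends $U\to P$ to the trivial square-zero extension of $U$ by $\Ob^\vee[1]$. It extends further to
\[
S_{C,L,k}:=\Spec_U\Sym(\Ob^\vee[1]),
\]
because the obstructions lie in the groups $H^{j+1}(U,\BT_P\otimes\Lambda^j\Ob^\vee)=0$, for $j\geq2$. The pullback of the universal pair, twisted by $L$, is an admissible family over $S_{C,L,k}$, and
\begin{equation}\label{testclass}
[S_{C,L,k}]^{\vir}=\mathrm{c}_k(\Ob)\cap[U].
\end{equation}

Now fix $n\geq n_0$. Consider the collection which consists of a Jouanolou cover of $P_n$ and of the families $S_{C,L,k}$ for \textit{all} $C$, all $L$, and all $k\leq n-n_0$. It is bounded by some $\ell\geq n-n_0$. We fix classes $D_\alpha$ and $\xi_\alpha$ for this collection, as in Proposition \ref{decomposition}. By homotopy invariance, (\ref{dec}) also holds for $S=P_n$.

\subsection{Hecke numbers}
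Since $\FR$ is smooth of dimension zero, each $\xi_\alpha$ is a class in $H_*(\FF^\ell_{k_\alpha}/\FR)$. It can therefore be pulled back to a class $\xi_{\alpha,T}$ over any Hecke base $T$. Using Lemma \ref{heckeproper}, we define
\[
c_k(T):=\sum_{\alpha\,:\,k_\alpha=k}\mathsf{q}_*\big(D_\alpha(I)\cap h^!\xi_{\alpha,T}\big)\in H_0(T/T)=H^0(T).
\]
This locally constant function is compatible with base change. Its value at a closed point thus depends only on the Hecke base defined by that point, and it is constant in connected families. We denote this value by $c_k(I')$.

\begin{lemma}\label{smoothvalue}
For $k\leq n-n_0$, we have $c_k(I_C\otimes L)=\binom{\deg N_C}{k}$.
\end{lemma}
\begin{proof}
Let $S=S_{C,L,k}$. The space $N(S,\FF_j)$ is empty for $j>k$, since $B$ is a quotient of $\CH^1(I)$.

It is also empty for $j<k$. Indeed, twisting by $L$ preserves $\FZ$. So a point would give a balanced pair of the form $\CO_X\to\CO_C(D')$, where $D'$ is an effective divisor of degree $k-j>0$. This contradicts Proposition \ref{algebra}, because $C$ is normal.

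For $j=k$, we have $Q_0=0$ and $B=\CH^1(I)$, so $N(S,\FF_k)$ has truncation $U$. By (\ref{dec}) and (\ref{testclass}),
\begin{equation}\label{testid}
\mathrm{c}_k(\Ob)\cap[U]=\sum_{\alpha\,:\,k_\alpha=k}D_\alpha(I)\cap\phi^!\xi_\alpha .
\end{equation}

Both $N(S,\FF_k)$ and $\mathsf{H}'$ are quasi-smooth over $\FF_k$, with the same underlying morphism from $U$. We claim that their relative tangent complexes have the same class in $K^0(U)$. Apart from the tangent bundle of the Jouanolou cover, which is common to both, these classes are direct images from $\mathcal{D}$. Write $\delta=\det N_C$. For $N(S,\FF_k)$, we get
\begin{multline*}
\BT_{\Sym^kC}-\Ob-\RHom(I_C\otimes L,B)+\RHom(B,B)\\
=\lambda-\delta-\lambda(N_C-\delta)+(1-\lambda)(1-N_C+\delta)=1-N_C .
\end{multline*}
For $\mathsf{H}'$, we get
\[
\RHom(B,I_C\otimes L)=-\delta\,(N_C^\vee-\delta^{-1})=1-N_C .
\]
This proves the claim.

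Since $\mathsf{H}'$ is affine and $\pi_k$ is smooth, the morphism $\widetilde\phi|_U$ extends to a lift $\mathsf{H}'\to A_k$. Write $\pi_k^!\xi_\alpha=z_*(\zeta\cap[Z])$. The quasi-smooth derived schemes
\[
N(S,\FF_k)\times_{A_k}Z\quad\text{and}\quad\mathsf{H}'\times_{A_k}Z
\]
have the same quasi-projective truncation, and their tangent complexes have the same $K$-theory class. By Siebert's formula \cite{Si}, a virtual class depends only on these two data. Hence the two pullbacks of $\xi_\alpha$ to $U$ agree.

By homotopy invariance, (\ref{testid}) now descends to $\Sym^kC$, with $\phi^!$ replaced by the pullback along $\mathsf{H}\to\FF_k$. Taking degrees and using (\ref{binomial}), we obtain the result.
\end{proof}

For a class $v\in K(X)$ of rank $1$, put $v^\circ=1-v\cdot\det(v)^{-1}$, and define
\[
\nu(v)=\ch_2(v^\circ)\cdot\mathrm{c}_1(X)-2\chi(v^\circ).
\]
This is a polynomial function of $\ch(v)$. It equals $\deg N_C$ for $I_C\otimes L$, and it equals $d_\beta-2j$ for a stable pair in $P_j$.

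\begin{prop}\label{value}
For $k\leq n-n_0$ and every closed point of a Hecke base, we have
\[
c_k(I')=\binom{\nu(I')}{k}.
\]
\end{prop}
\noindent\textit{Proof, Step 1.}
Apply Lemma \ref{presentation}, with $\ell-k$ in place of $\ell$, to write $I'$ as the cone of $V\to K\to\sigma$. Scaling $d\colon V\to K$ makes the affine line into a Hecke base. It connects $I'$ with $V[1]\oplus\sigma$.

Next, the complex $V[1]\oplus\sigma$, with its morphism to $Q$, makes the whole of $A_0$ into a Hecke base. By Lemma \ref{frames} (2), we can move to a point where $m$ is surjective. There $Q=0$, and $\sigma=K$ is a vector bundle. Hence
\[
c_k(I')=c_k(V[1]\oplus K),\qquad [I']=[K]-[V],
\]
for two vector bundles $V$ and $K$ on $X$.
\smallskip

\textit{Step 2.}
We claim that
\[
f(t):=c_k(V(-t)[1]\oplus K)
\]
is a polynomial function of $t\in\BZ$. We have
\[
\RHom(B[-2],V(-t)[1]\oplus K)=\Hom(V^\vee(t),B^D)\oplus H^0(K\otimes B^D)[-1].
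\]
Let $\pi\colon\Quot(V^\vee(t),k)\to\FM_k$ be the smooth morphism which sends a quotient $B^D$ to $B$. Then
\[
f(t)=\sum_{\alpha\,:\,k_\alpha=k}\int_{\Quot(V^\vee(t),k)}D_\alpha(I)\cdot\mathrm{c}_{\mathrm{top}}\big(H^0(K\otimes B^D)\big)\cap\pi^!(\xi_\alpha|_{\FM_k}).
\]

Twisting identifies all these Quot schemes with $\Quot(V^\vee,k)$. By the Grothendieck--Riemann--Roch theorem, the cohomology classes in the integrand then depend polynomially on $t$. The class $\xi_\alpha|_{\FM_k}$ is replaced by its image under $\theta^t$, where $\theta$ is the automorphism $B\mapsto B(1)$ of $\FM_k$.

The stack $\FM_k$ is covered by finitely many open substacks, on each of which the support of $B$ avoids a fixed hyperplane. On each of them, $\theta$ is isomorphic to the identity. By the localisation sequence, $\theta$ acts unipotently on $H_*(\FM_k)$. So $\theta^t$ is polynomial in $t$, and the claim follows.
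\smallskip

\textit{Step 3.}
For $t\gg0$, a general morphism $V(-t)\to K$ drops rank along a smooth curve $C_t$. By the Hilbert--Burch theorem, its cone is $I_{C_t}\otimes L_t$ for a line bundle $L_t$. Scaling this morphism to zero and using Lemma \ref{smoothvalue}, we obtain
\[
f(t)=c_k(I_{C_t}\otimes L_t)=\binom{\nu([K]-[V(-t)])}{k}\quad\text{for }t\gg0 .
\]
Both sides are polynomials in $t$, so they also agree at $t=0$. \qed

\subsection{The comparison formula}
For $\gamma_i\in H^*(X)$, we define the \textit{balanced invariants}
\[
\langle\gamma_1\cdots\gamma_m\rangle^{bal}_{g,\beta}:=\int_{[R_{1-g}]^{\vir}}\prod_{i=1}^m\Big(\int_X\gamma_i\cdot\ch_2(F)\Big),
\]
where $F$ is the universal sheaf. The same integrals over $[P_n]^{\vir}$ are the primary stable pair invariants $\langle\gamma_1\cdots\gamma_m\rangle^{PT}_{n,\beta}$.

\begin{thm}\label{main}
For every smooth projective threefold $X$ and every class $\beta\neq0$, we have
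\[
\sum_n\cyc_*[P_n]^{\vir}\,q^n=\sum_n\cyc_*[R_n]^{\vir}\,q^n(1+q)^{d_\beta-2n}
\]
in $H_{2d_\beta}(\Chow(X,\beta))(\!(q)\!)$. Likewise,
\[
\sum_n\langle\gamma_1\cdots\gamma_m\rangle^{PT}_{n,\beta}\,q^n=\sum_g\langle\gamma_1\cdots\gamma_m\rangle^{bal}_{g,\beta}\;q^{1-g}(1+q)^{2g-2+d_\beta}.
\]
\end{thm}
\begin{proof}
Fix $n$, and apply (\ref{dec}) to $P_n$, with the classes chosen in Section \ref{sectest}. By Lemma \ref{heckeiso}, the terms with $k_\alpha=k$ are pushed forward from the class
\[
\Xi_k=\sum_{\alpha\,:\,k_\alpha=k}D_\alpha(I)\cap\phi^!\xi_\alpha\in H_*(\mathsf{H}_k(R_{n-k})).
\]
This space is empty for $k>n-n_0$.

The morphism $\phi$ is the composition of $h$ with a base change of the quasi-smooth morphism $R_{n-k}\to\FR$. By the commutativity of the bivariant product, $\phi^!\xi_\alpha$ is the product of $h^!\xi_{\alpha,R_{n-k}}$ with $[R_{n-k}]^{\vir}$. Proposition \ref{value} then gives
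\[
\mathsf{q}_*\Xi_k=c_k(R_{n-k})\cap[R_{n-k}]^{\vir}=\binom{d_\beta-2(n-k)}{k}[R_{n-k}]^{\vir}.
\]

On $\mathsf{H}_k(R_{n-k})$, the pairs $I$ and $I'$ have the same cycle. Hence
\[
\cyc_*[P_n]^{\vir}=\sum_{k\geq0}\binom{d_\beta-2(n-k)}{k}\cyc_*[R_{n-k}]^{\vir},
\]
which is the first formula. Since $B$ is supported in codimension three, we also have $\ch_2(I)=\ch_2(I')$. This gives the second.
\end{proof}

\section{Gopakumar--Vafa invariants}\label{secGV}

\subsection{Reduced classes}

\begin{cor}\label{reduced}
Let $X$ be any smooth projective threefold, and assume that all effective cycles of class $\beta$ are reduced. Then the right-hand sides in Theorem \ref{main} are finite sums. A genus $g$ can occur only if
\[
\min_C\big(1-\chi(\CO_{\widetilde C})\big)\leq g\leq\max_C\big(1-\chi(\CO_C)\big),
\]
where $C$ runs over the reduced curves of class $\beta$, and $\widetilde C$ is the normalisation of $C$.
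\end{cor}
\begin{proof}
By Proposition \ref{algebra}, the sheaf of a balanced pair supported on $C$ satisfies $\CO_C\subset F\subset\CO_{\widetilde C}$. The number $\chi(\CO_{\widetilde C})$ is bounded above by the degree of $\beta$.
\end{proof}

\subsection{Unramified invariants}
We abbreviate the insertions by $\gamma$. Let $Z_{PT}(q)$ be the series of the invariants $\langle\gamma\rangle^{PT}_{n,\beta}$. Let $Z_{GW}(u)=\sum_g\langle\gamma\rangle^{GW}_{g,\beta}u^{2g-2}$ be the Gromov--Witten series of possibly disconnected curves without contracted connected components. We use the same convention for unramified invariants, and we set
\[
-q=e^{iu},\qquad w=\frac{(1+q)^2}{q}=4\sin^2(u/2).
\]
We need two results.
\begin{itemize}
\item By the main theorem of \cite{N},
\[
Z_{GW}(u)=\left(\frac{\sin(u/2)}{u/2}\right)^{d_\beta}\sum_g\langle\gamma\rangle^{uGW}_{g,\beta}\,w^{g-1}.
\]
\item By \cite{Pa}, if $-K_X$ is nef, then $Z_{PT}(q)$ is the expansion of a rational function, and
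\[
(-q)^{-d_\beta/2}Z_{PT}(q)=(-iu)^{d_\beta}Z_{GW}(u).
\]
\end{itemize}

\begin{cor}\label{twosides}
Assume that $-K_X$ is nef. There is a rational function $\Phi(w)$ whose expansions at $w=0$ and $w=\infty$ are
\[
\sum_g\langle\gamma\rangle^{uGW}_{g,\beta}\,w^{g-1}\quad\text{and}\quad\sum_g\langle\gamma\rangle^{bal}_{g,\beta}\,w^{g-1},
\]
respectively. If one of the two sums is finite, then $\langle\gamma\rangle^{uGW}_{g,\beta}=\langle\gamma\rangle^{bal}_{g,\beta}$ for all $g$.
\end{cor}
\begin{proof}
Put $\Phi=(1+q)^{-d_\beta}Z_{PT}(q)$. Since $(-q)^{-1/2}(1+q)=-2i\sin(u/2)$, the two results above show that the expansion of $\Phi$ at $u=0$ is the first series. This series is even in $u$. So $\Phi$ is invariant under $q\mapsto q^{-1}$, and it is a rational function of $w$. By Theorem \ref{main}, its expansion at $q=0$, that is, at $w=\infty$, is the second series.
\end{proof}

The equality of the two theories in each genus holds, for example, in the situation of Corollary \ref{reduced} with $-K_X$ nef. It also holds for Fano threefolds with point and curve insertions, by \cite{N,DW}.

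\subsection{Calabi--Yau threefolds}
Let $K_X$ be trivial. We define the connected balanced invariants by
\[
\sum_{\beta\neq0}\sum_gr_{g,\beta}\,w^{g-1}v^\beta=\log\Big(1+\sum_{\beta\neq0}\sum_g\deg[R_{1-g}(X,\beta)]^{\vir}\,w^{g-1}v^\beta\Big).
\]
The Gopakumar--Vafa invariants $n_{g,\beta}$ are defined by requiring that the connected Gromov--Witten series in the class $\beta$ be
\begin{equation}\label{GVformula}
\sum_{k\beta'=\beta}\frac1k\sum_{g\geq0}n_{g,\beta'}\,w_k^{\,g-1},\qquad w_k=4\sin^2(ku/2).
\end{equation}
Each $w_k$ is a polynomial of degree $k$ in $w$. For each class, only finitely many $n_{g,\beta}$ are non-zero \cite{DIW}. So (\ref{GVformula}) is a rational function of $w$.

\begin{cor}\label{GV}
Let $\mu$ be the M\"obius function. For every class $\beta\neq0$, we have the following identities in $\BQ(\!(w^{-1})\!)$:
\begin{align*}
\sum_gr_{g,\beta}\,w^{g-1}&=\sum_{k\beta'=\beta}\frac1k\sum_{g\geq0}n_{g,\beta'}\,w_k^{\,g-1},\\
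\sum_{g\geq0}n_{g,\beta}\,w^{g-1}&=\sum_{k\beta'=\beta}\frac{\mu(k)}k\sum_gr_{g,\beta'}\,w_k^{\,g-1}.
\end{align*}
In particular, $r_{0,\beta}=n_{0,\beta}$ for all $\beta$, and $r_{g,\beta}=n_{g,\beta}$ for all $g\geq 0$ if $\beta$ is primitive.
\end{cor}
\begin{proof}
Take the logarithm of the generating series of the rational functions $\Phi$ from Corollary \ref{twosides}. The coefficient of $v^\beta$ is a rational function of $w$. Its expansion at zero is the connected Gromov--Witten series, so it equals (\ref{GVformula}). Its expansion at infinity is $\sum_gr_{g,\beta}w^{g-1}$. This proves the first identity.

The second follows by M\"obius inversion, because $w_j\circ w_k=w_{jk}$.

Finally, let $k\geq2$. Then $w_k^{\,g-1}$ is a polynomial for $g\geq1$, and $w_k^{-1}=O(w^{-k})$. So only the term $k=1$ contributes to the coefficient of $w^{-1}$, and $r_{0,\beta}=n_{0,\beta}$.
\end{proof}

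\end{document}
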